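\documentclass[11pt]{amsart}

\usepackage{enumitem}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
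\newcommand{\bV}{\mathbf{V}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cM}{\mathcal{M}}

\title[Arithmeticity of approximate lattices]{Arithmeticity and commensurators of approximate lattices in $S$-adic linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Machado showed that approximate lattices in unipotent $S$-adic linear groups are cut out of $S$-arithmetic groups. We remove the unipotence assumption. In an $S$-adic linear group without central torus, a Zariski-dense approximate lattice is arithmetic if and only if its commensurator has non-discrete image in every simple quotient of rank one. The arithmetic structure is then unique. Central tori are accounted for by one additional central homomorphism.

The condition is empty for solvable groups. In general, the result extends Margulis' commensurator criterion to approximate lattices in groups with arbitrary radical. The proof relies on a vanishing theorem for those quasi-cocycles of a rank one lattice that are invariant under a dense commensurating subgroup.
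\end{abstract}

\maketitle

\section{Introduction}

Meyer \cite{Mey} proved that approximate lattices of Euclidean spaces come from lattices in spaces of higher dimension. Bj\"orklund and Hartnick \cite{BH} asked what remains of this in non-commutative groups, and much is now known through work of Hrushovski \cite{Hru} and Machado \cite{MacSol, MacClosed, MacStr, Mac}. We are concerned with the strongest form of Meyer's theorem, in which the lattice is required to be an $S$-arithmetic group.

Let $S$ be a finite set of places of $\Q$. An \emph{$S$-adic linear group} is a product $G=\prod_{v\in S}\bG_v(\Q_v)$, where $\bG_v$ is a linear algebraic $\Q_v$-group. Trivial factors are allowed, so we assume that $\infty\in S$. For a $\Q$-group $\bG$ we put $\bG_S:=\prod_{v\in S}\bG(\Q_v)$, and $\Z_S$ denotes the ring of $S$-integers.

An \emph{approximate subgroup} is a symmetric set $\Lambda\ni e$ such that finitely many translates of $\Lambda$ cover $\Lambda^2$. It is an \emph{approximate lattice} of $G$ if it is locally finite (equivalently, uniformly discrete) and $G=\Lambda\mathcal F$ for some $\mathcal F$ of finite Haar measure. A \emph{cut-and-project scheme} $(G,H,\Gamma)$ consists of a lattice $\Gamma$ in a product $G\times H$ of locally compact groups. Its \emph{model sets} are the projections to $G$ of the sets $\Gamma\cap(G\times W_0)$, for $W_0$ a symmetric relatively compact neighbourhood of $e$ in the \emph{internal space} $H$. They are approximate lattices.

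We call $\Lambda$ \emph{Zariski-dense} if it is not covered by finitely many cosets of a proper algebraic subgroup. This assumption costs nothing: every approximate lattice is commensurable with a Zariski-dense approximate lattice of an algebraic subgroup (Lemma \ref{L:hull}).

\subsection{Meyer's theorem beyond unipotent groups}
Our starting point is the following result.

\begin{theorem*}[{Machado, \cite[Prop.~1.1]{Mac}}]
Let $\Lambda$ be an approximate lattice in a unipotent $S$-adic linear group $U$. There are a unipotent $\Q$-group $\bU$, a decomposition $\bU_S=U_1\times U_2$ into algebraic subgroups and a regular surjection $\pi:\bU_S\to U$ with kernel $U_2$, such that $\Lambda$ is commensurable with the image of a model set of $(U_1,U_2,\bU(\Z_S))$. Automorphisms of $U$ commensurating $\Lambda$ lift to $\Q$-automorphisms of $\bU$ that stabilise $U_1$ and $U_2$.
\end{theorem*}

To state the general case, let $\bG$ be a connected $\Q$-group and $G_1$ a closed normal subgroup of $\bG_S$. Choose a compact symmetric neighbourhood $W$ of $e$ in $\bG_S$ and set
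$$\cM(\bG,G_1):=\bG(\Z_S)\cap G_1W .$$
Already for solvable groups one cannot ask $G_1$ to be algebraic (\S\ref{S:examples}), but the failure is of a very restricted kind. A \emph{shear} of $\bG_S$ is an automorphism of the form
$$\theta(g)=\exp\Big(\sum_j \log|\chi_j(g_{v_j})|_{v_j}\, z_j\Big)\,g,$$
where $\chi_j$ is a $\Q_{v_j}$-character of $\bG$, $v_j\in S$, and $z_j$ lies in the Lie algebra of the unipotent part of the centre of $\bG(\R)$. A regular homomorphism defined on $\bG_S$ is an \emph{epimorphism} if it is onto as a morphism of algebraic groups at each place. It is \emph{faithful} if its kernel contains no algebraic group $\mathbf N_S$ with $\mathbf N$ a non-trivial normal $\Q$-subgroup.

\begin{definition}\label{D:datum}
An \emph{arithmetic datum} for $G$ is a triple $(\bG,\pi,G_1)$ such that:
\begin{enumerate}
\item $\bG$ is a connected $\Q$-group with no non-trivial $\Q$-character, and $\pi:\bG_S\to G$ is a faithful epimorphism;
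\item $G_1=\theta(N)$, where $\theta$ is a shear and $N$ is a normal algebraic subgroup of $\bG_S$ generated, as an algebraic group, by unipotent subgroups and split tori;
\item $\pi_{|G_1}$ has finite kernel and closed co-compact image;
\item $\cM(\bG,G_1)$ is Zariski-dense in $\bG$.
\end{enumerate}
An approximate lattice of $G$ is \emph{arithmetic} if it is commensurable with $\pi(\cM(\bG,G_1))$ for some arithmetic datum.
\end{definition}

The set $\pi(\cM(\bG,G_1))$ is a model set whose lattice is $\bG(\Z_S)$ and whose internal space $\bG_S/G_1$ is, up to finite index, an $S$-adic linear group (Proposition \ref{P:scheme}). By a \emph{rank one quotient} of $G$ we mean an epimorphism onto an adjoint $\Q_v$-simple group of $\Q_v$-rank one.

\begin{theorem}[Arithmeticity criterion]\label{T:main}
Let $\Lambda$ be a Zariski-dense approximate lattice in an $S$-adic linear group $G$ with no non-trivial central torus. The following are equivalent:
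\begin{enumerate}[label=(\roman*)]
\item $\Comm_G(\Lambda)$ has non-discrete image in every rank one quotient of $G$;
\item the closure of $\Comm_G(\Lambda)$ has finite index in $G$;
\item $\Lambda$ is arithmetic.
\end{enumerate}
In that case the datum $(\bG,\pi,G_1)$ is unique up to a unique isomorphism. In particular, every regular automorphism $\alpha$ of $G$ commensurating $\Lambda$ lifts to a unique $\Q$-automorphism $\alpha_{\bG}$ with $\pi\circ\alpha_{\bG}=\alpha\circ\pi$, and $\alpha_{\bG}$ stabilises $G_1$ and $\ker\pi$. If the radical of $G$ is unipotent, or if the centre of $G$ is finite, then $G_1$ is algebraic.
\end{theorem}

\begin{corollary}\label{C:class}
Suppose that $G$ has no non-trivial central torus, and that $G$ is solvable or, more generally, has no rank one quotient. Then commensurability classes of Zariski-dense approximate lattices of $G$ correspond bijectively to isomorphism classes of arithmetic data for $G$.
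\end{corollary}

For unipotent $G$, Theorem \ref{T:main} reduces to Machado's theorem. For semi-simple $G$ without compact factors, the criterion is due to Margulis \cite{Mar} for lattices and to Hrushovski \cite{Hru} for approximate lattices. Both cases are used in our proof.

The closest earlier work on general $G$ is \cite{MacStr}. There Machado parametrises by quasi-cocycles the approximate lattices with given solvable and semi-simple parts. Assuming that no rank one image of $\Lambda$ lies in a lattice, he shows that $\Lambda$ is commensurable with a model set, and he obtains an arithmeticity theorem for perfect groups of higher rank. Theorem \ref{T:main} needs neither perfectness nor higher rank, and its condition is necessary. We do use the higher rank vanishing theorem of \cite{MacStr}. For solvable groups the existence of some cut-and-project scheme was known \cite{MacSol,MacClosed}. Related constructions for lattices in real Lie groups with radical are found in \cite{Mos,Stu}.

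\subsection{Central tori}
The lattice $\exp(\Z)\subset\R^*$ is not arithmetic, since characters take algebraic values on $\bG(\Q)$. So central tori have to be excluded from Theorem \ref{T:main}. The next result says that exponentials of this sort are all that they add.

\begin{theorem}[The general case]\label{T:general}
Let $\Lambda$ be a Zariski-dense approximate lattice in any $S$-adic linear group $G$. Let $C$ be the maximal central torus, and let $G'$ be a connected normal algebraic subgroup such that $G'\times C\to G$ is an isogeny. Then each of (i) and (ii) is equivalent to:
\begin{enumerate}
\item[(iii$'$)] there are a subgroup $B$ of some $\R^n$, an abstract homomorphism $\epsilon:B\to C$ and an arithmetic approximate lattice $\Lambda^\sharp$ of $G'\times\R^n$, contained in $G'\times B$, such that $\Lambda$ is commensurable with $\{g\,\epsilon(x):(g,x)\in\Lambda^\sharp\}$.
\end{enumerate}
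These conditions imply that $\Lambda$ is commensurable with a model set.
\end{theorem}

\subsection{Outline of the paper}
In \S\ref{S:data} we study arithmetic data and prove their uniqueness. In \S\ref{S:qc} we prove the vanishing theorem in rank one. In \S\ref{S:action} we let the commensurator act on the unipotent radical, following an idea from \cite[\S 4.3]{Mac}. This produces a $\Q$-structure modulo the centre of the unipotent radical. That centre is dealt with in \S\ref{S:centre}, which is where shears appear. The proofs are completed in \S\ref{S:proofs}. An appendix gathers general facts on approximate subgroups.

\subsection{Notation}
We write $X\prec Y$ if $X\subset FY$ for a finite set $F$. Approximate subgroups are \emph{commensurable}, written $X\sim Y$, if $X\prec Y\prec X$. The group $\Comm_G(\Lambda)$ consists of the $g$ with $g\Lambda g^{-1}\sim\Lambda$. For a subgroup $H$ we put $\Lambda_H:=\Lambda^2\cap H$. The adeles, the finite adeles and the adeles away from $S$ are denoted $\A$, $\A_f$ and $\A^S$. The real and the totally disconnected factors of an $S$-adic group $N$ are $N_\infty$ and $N_f$.

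\section{Arithmetic data}\label{S:data}

\subsection{$S$-adic linear groups}
Algebraic notions, including connectedness of algebraic groups, are understood place by place. We use the following standard facts, for which see \cite{PR,Mar}.

An epimorphism is open and its image has finite index. A morphism with finite kernel is proper on local and on adelic points. A $\Q$-isogeny sends $S$-arithmetic groups to $S$-arithmetic groups. If $\bG$ is a connected $\Q$-group, then $\bG(\Q)$ is Zariski-dense and its closure in $\bG_S$ has finite index \cite[\S 7.3]{PR}. If moreover $\bG$ has no non-trivial $\Q$-character, then $\bG(\Z_S)$ is a lattice in $\bG_S$.

A connected group has a Levi decomposition $U\rtimes M$ with $U$ unipotent and $M$ reductive, and every reductive subgroup is conjugate into $M$. It follows that every normal algebraic subgroup $N$ satisfies
\begin{equation}\label{E:levi}
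N=(N\cap U)\rtimes(N\cap M).
\end{equation}

\subsection{Model sets from arithmetic data}
Let $G_1$ be a closed normal subgroup of $\bG_S$. Say that $X\subset\bG(\Q)$ is \emph{bounded modulo $G_1$} if its image in $\bG(\A)/G_1$ is relatively compact. Since $\cM(\bG,G_1)$ is the inverse image of a compact neighbourhood of $e$ in that group,
\begin{equation}\label{E:bounded}
X\text{ is bounded modulo }G_1\iff X\prec\cM(\bG,G_1).
\end{equation}
So $\cM(\bG,G_1)$ is an approximate subgroup, it is commensurated by $\bG(\Q)$, and its commensurability class does not depend on $W$. Its image under a continuous homomorphism that is proper on $G_1$ is locally finite.

\begin{proposition}\label{P:scheme}
Let $(\bG,\pi,G_1)$ be an arithmetic datum for $G$. Then $H:=\bG_S/G_1$ is isomorphic to an open subgroup of finite index of an $S$-adic linear group. The triple $(G,H,\bG(\Z_S))$ is a cut-and-project scheme, and $\pi(\cM(\bG,G_1))$ is a Zariski-dense model set of it that satisfies (ii).
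\end{proposition}

\begin{proof}
The shear $\theta$ identifies $\bG_S/N$ with $H$. Let $\tau:\bG_S\to H$ be the projection. By (3) of Definition \ref{D:datum} the map $(\pi,\tau)$ is proper. Its image contains $\pi(G_1)\times\tau(\ker\pi)$, which is closed, normal and co-compact in $\pi(\bG_S)\times H$. So the image has finite co-volume in $G\times H$, and $\bG(\Z_S)$ maps to a lattice. Zariski-density follows from (4). Finally, $\pi(\bG(\Q))$ commensurates the model set, which gives (ii).
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{L:goursat}
Let $\bG,\bG'$ be connected $\Q$-groups and let $\pi:\bG_S\to G$, $\pi':\bG'_S\to G$ be faithful. Then $\pi$ is injective on $\bG(\Q)$. If $\Xi\subset\bG(\Q)$ and $\Xi'\subset\bG'(\Q)$ are Zariski-dense approximate subgroups with $\pi(\Xi)\sim\pi'(\Xi')$, there is a unique $\Q$-isomorphism $\beta:\bG\to\bG'$ with $\pi'\circ\beta=\pi$. It satisfies $\beta(\Xi)\sim\Xi'$.
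\end{lemma}

\begin{proof}
The Zariski-closure of $\bG(\Q)\cap\ker\pi$ is a normal $\Q$-subgroup killed by $\pi$, hence is trivial. Let $\mathbf J$ be the Zariski-closure of the group of rational pairs $(x,y)$ with $\pi(x)=\pi'(y)$. This equation holds on $\mathbf J$ at every place of $S$. Finitely many cosets of the projections of $\mathbf J$ cover $\Xi$ and $\Xi'$, so both projections are onto. Their kernels are then normal $\Q$-subgroups of $\bG'$ and $\bG$ killed by $\pi'$ and $\pi$, hence are trivial. Thus $\mathbf J$ is the graph of an isomorphism $\beta$. The remaining claims follow from injectivity on rational points.
\end{proof}

\begin{lemma}\label{L:inclusion}
Let $\bG$ be connected with no non-trivial $\Q$-character. Let $G_1=\theta(N)$ and $G_1'=\theta'(N')$ be as in (2) of Definition \ref{D:datum}. If $\cM(\bG,G_1)$ is bounded modulo $G_1'$, then $G_1\subset G_1'$.
\end{lemma}

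\begin{proof}
The set $X:=W(\bG(\Z_S)\cap G_1W^2)W$ has bounded image in $\bG_S/G_1'$. If $G_1$ had unbounded image, we could find infinitely many $g_n\in G_1$ with $g_ng_m^{-1}\notin X$ for $n\neq m$. The sets $Wg_n$ would have pairwise disjoint images of equal positive measure in $\bG(\Z_S)\backslash\bG_S$, which is absurd.

So $\theta''(N)$ has bounded image in $\bG_S/N'$, where $\theta''=\theta'^{-1}\theta$ is a shear, say $\theta''(g)=\varphi(g)g$. Shears fix unipotent elements, so the unipotent subgroups of $N$ lie in $N'$. Shears are trivial modulo the unipotent radical, so the split tori of $N$ have unipotent, hence trivial, image in $\bG_S/N'$. Thus $N\subset N'$. Now $\varphi(N)$ is a subgroup of a real vector group and is bounded modulo $N'$, so it lies in $N'$ as well. Therefore $\theta''(N)\subset N'$.
\end{proof}

\subsection{Two examples}\label{S:examples}
Suppose that $\Lambda$ is arithmetic with $G_1$ algebraic. Let $U$ be the unipotent radical of $G$ and $\bG=\bU\rtimes\bM$ a Levi decomposition. By \eqref{E:levi}, $\cM(\bG,G_1)\subset X\bM(\Q)$ for some $X\subset\bU(\Q)$ bounded modulo $G_1$. Hence $f(\Lambda)\prec f(\Lambda_U)$ for every regular homomorphism $f:G\to\R$. This fails for the last coordinate in both of the following examples.

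Let $G=(\R^2\rtimes\R^*)\times\R$, where $t\in\R^*$ acts with eigenvalues $t^{\pm1}$. Embed $\Z[\sqrt3]$ in $\R^2$ through its two real places and let $\beta$ be irrational. The lattice
$$\{(x,(2+\sqrt3)^n,m+n\beta):x\in\Z[\sqrt3],\ m,n\in\Z\}$$
shows that shears cannot be omitted from Definition \ref{D:datum}.

Next, let $\Gamma\subset\SL_2(\Z)$ be free of finite index and let $h:\Gamma\to\R$ be a homomorphism taking an irrational value. The lattice $\{(\gamma,h(\gamma)+m):\gamma\in\Gamma,m\in\Z\}$ of $\SL_2(\R)\times\R$ has arithmetic solvable and semi-simple parts. By the last assertion of Theorem \ref{T:main} it is not arithmetic. So (i) cannot be tested on the semi-simple part of $\Lambda$ alone.

\subsection{Semi-simple groups}
A \emph{block} consists of a number field $K$, a simply connected absolutely almost simple $K$-group $\bH$, and a non-empty set $I$ of places of $K$ above $S$ at which $\bH$ is isotropic. Let $I^+$ be the union of $I$ and the Archimedean places. The block is \emph{small} if the ranks of $\bH$ at the places of $I^+$ add up to $1$, and \emph{large} otherwise. Given finitely many blocks $(K_i,\bH_i,I_i)$ we write
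$$\bL_i=\Res_{K_i/\Q}\bH_i,\quad L_{1,i}=\prod_{w\in I_i}\bH_i(K_{i,w}),\quad \bL=\prod_i\bL_i,\quad L_1=\prod_iL_{1,i}.$$
The corresponding adjoint groups are denoted with a bar.

\begin{theorem}[Hrushovski, Margulis]\label{T:ss}
Let $\Xi$ be an approximate lattice in an adjoint semi-simple $S$-adic group $L$ without compact factors, and suppose that $\Xi$ satisfies (i). Then there are blocks and an isomorphism $\bar L_1\simeq L$ under which $\Xi$ is commensurable with the projection of $\cM(\bar\bL,\bar L_1)$.
\end{theorem}

Indeed, by \cite[Thm 7.4]{Hru}, $\Xi$ is commensurable with a product of approximate lattices of this form and of irreducible lattices. The latter are arithmetic by Margulis' arithmeticity theorem in higher rank and by his commensurator criterion in rank one \cite[Ch.~IX]{Mar}. The image of $\cM(\bL,L_1)$ in $L$ is a model set, so by Proposition \ref{P:AL}(3) it too is commensurable with $\Xi$.

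\begin{theorem}[{Margulis, \cite[Ch.~VIII, Thm B]{Mar}}]\label{T:super}
Let $K,\bH$ be as in a block. Let $D\subset\bH(K)$ be $J$-arithmetic, where $J$ is a finite set of places, containing the Archimedean ones, over which $\bH$ has total rank at least $2$. Every homomorphism from $D$ to the $k$-points of a linear algebraic group over a field $k$ of characteristic $0$ agrees, on a finite index subgroup, with a $k$-morphism defined on $\Res_{K/\Q}\bH$.
\end{theorem}

The group $D$ is finitely generated. Taking an affine group as target, we see that $H^1(D,E)=0$ for every finite dimensional $\Q$-representation $E$, and that $[D,D]$ has finite index in $D$.

\section{Quasi-cocycles and commensurators}\label{S:qc}

Let $\Xi$ be an approximate subgroup and let $\langle\Xi\rangle$ act linearly on a finite dimensional real vector space $B$. A map $q:\langle\Xi\rangle\to B$ is a \emph{quasi-cocycle of $\Xi$} if
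$$\partial q(\gamma,\gamma'):=q(\gamma\gamma')-q(\gamma)-\gamma q(\gamma')$$
is bounded on $\Xi^n\times\Xi^n$ for every $n$. The following extends a theorem of Burger and Monod \cite{BM}.

\begin{theorem}[{Machado, \cite[Thm 1.3]{MacStr}}]\label{T:vanish}
Let $\Xi$ be an approximate lattice in a semi-simple $S$-adic group. Suppose that there is no rank one quotient in which the image of $\Xi$ is contained in a lattice. If $\Xi$ acts on $B$ by uniformly bounded operators, then every quasi-cocycle of $\Xi$ is bounded on $\Xi$.
\end{theorem}

Rank one lattices have many unbounded quasi-cocycles. We show that none of them is invariant under a larger arithmetic group.

\begin{proposition}[Vanishing in rank one]\label{P:rankone}
Let $(K,\bH,I)$ be a small block, $I=\{w_0\}$, and let $w\neq w_0$ be a finite place at which $\bH$ is isotropic. Let $\Gamma\subset D$ be subgroups of $\bH(K)$ that are $I^+$-arithmetic and $(I^+\cup\{w\})$-arithmetic respectively. Let $D$ act on $B$ through a continuous orthogonal representation of the compact group $O=\prod_{u\in I^+\setminus I}\bH(K_u)$. Let $q:\Gamma\to B$ be a quasi-cocycle such that, for each $d\in D$, the map
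$$\gamma\mapsto q(d\gamma d^{-1})-dq(\gamma)$$
is bounded on $\Gamma_d:=\Gamma\cap d^{-1}\Gamma d$. Then $q$ is bounded.
\end{proposition}

\begin{proof}
We extend $\partial q$ to $D$ by means of the boundary, then extend $q$ by means of the building at $w$, and finally apply Theorem \ref{T:vanish} to $D$.

\emph{Extending $\partial q$.} Let $\mathcal B$ be the quotient of $\bH(K_{w_0})$ by a minimal parabolic subgroup, with a quasi-invariant probability measure $\nu$. A lattice $\Gamma'\subset\Gamma$ acts on $\mathcal B$ amenably, and doubly ergodically with coefficients in $B$. By \cite{BM} (see also \cite[\S 7.5, \S 11]{Mon}), $H^2_b(\Gamma',B)$ is therefore isomorphic to the space of $\Gamma'$-equivariant alternating cocycles $\omega\in L^\infty(\mathcal B^3,B)$. The isomorphism does not depend on $\nu$ and sends $\omega$ to the class of
$$\kappa_\omega(g,h)=\int\omega(\xi_0,g\xi_1,gh\xi_2)\,d\nu^3(\xi_0,\xi_1,\xi_2).$$

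Let $\omega$ correspond to the class of $\partial q$. For $d\in D$ put $q^d(\gamma)=d^{-1}q(d\gamma d^{-1})$. By a change of variables, the class of $\partial q^d$ in $H^2_b(\Gamma_d,B)$ corresponds to $d^{-1}\omega(d\,\cdot)$. As $q^d-q$ is bounded, this cocycle equals $\omega$. So $\omega$ is $D$-equivariant, and $\kappa:=\kappa_\omega$ is a bounded normalised $2$-cocycle on all of $D$. After changing $q$ by a bounded map, $\partial q=\kappa$ on $\Gamma$.

\emph{A central extension.} Let $\hat D=B\times D$ with the product
$$(x,g)(y,h)=(x+gy+\kappa(g,h),gh).$$
Then $\sigma(\gamma)=(q(\gamma),\gamma)$ is a homomorphism $\Gamma\to\hat D$. Let $\hat D_0$ be the subgroup of those $\hat d=(x,d)$ for which
\begin{equation}\label{E:germ}
\hat d\sigma(\gamma)\hat d^{-1}=\sigma(d\gamma d^{-1})
\end{equation}
holds for all $\gamma$ in some finite index subgroup of $\Gamma$. It contains $\sigma(\Gamma)$.

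For $\hat d=(0,d)$, the two sides of \eqref{E:germ} are homomorphisms on $\Gamma_d$ with the same projection to $D$. They differ by a $1$-cocycle, which is bounded by the assumption on $q$ and the boundedness of $\kappa$. A bounded $1$-cocycle of an orthogonal representation is a coboundary. So \eqref{E:germ} holds for another lift of $d$, and $\hat D_0\to D$ is onto. Its kernel $B_0$ consists of the vectors fixed by a finite index subgroup of $\Gamma$. Such subgroups are dense in the connected group $O$ by strong approximation. Hence $B_0$ is central in $\hat D_0$.

\emph{Splitting the extension.} By strong approximation $D$ is dense in $\bH(K_w)$. So a chamber is a strict fundamental domain for the action of $D$ on the Bruhat--Tits building of $\bH(K_w)$. As the building is simply connected, $D$ is the direct limit of the stabilisers $D_F$ of the faces $F$ of this chamber \cite[II.12.21]{BrH}. Each $D_F$ is commensurable with $\Gamma$.

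We claim that there is a unique homomorphic section $\sigma_F:D_F\to\hat D_0$ agreeing with $\sigma$ on a finite index subgroup. The inverse image $\hat D_F\subset\hat D_0$ of $D_F$ is a finite union of cosets of $B_0\sigma(\Gamma\cap D_F)$. Choose a finite index normal subgroup $\Gamma'\subset\Gamma$ of $D_F$ on which \eqref{E:germ} holds for a set of coset representatives. Then $\sigma(\Gamma')$ is normal in $\hat D_F$. The quotient is an extension of the finite group $D_F/\Gamma'$ by the real vector space $B_0$, so it splits. This gives $\sigma_F$. Two choices differ by a homomorphism $D_F\to B_0$ with finite image, so they coincide.

By uniqueness the $\sigma_F$ are compatible with inclusions. They therefore define a homomorphic section $d\mapsto(Q(d),d)$ over $D$. Then $\partial Q=\kappa$ is bounded. The group $D$ is a lattice in $\bH(K_{w_0})\times\bH(K_w)$ with dense projections, so $Q$ is bounded by Theorem \ref{T:vanish}. Since $q=Q$ on a finite index subgroup of $\Gamma$, the quasi-cocycle $q$ is bounded.
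\end{proof}

\section{The action on the unipotent radical}\label{S:action}

In \S\ref{S:action} and \S\ref{S:centre}, $G$ and $\Lambda$ are as in Theorem \ref{T:main}, and $\Delta:=\Comm_G(\Lambda)$ satisfies (i). Let $R$ be the radical of $G$, $U$ its unipotent radical and $V$ the centre of $U$. We call $X\subset\Delta$ \emph{$\Lambda$-bounded} if $X\prec\Lambda$. Such sets are stable under products and inverses (Lemma \ref{L:basic}).

\subsection{The unipotent radical}
We need two intersection theorems of Machado \cite[Thm 4.9, Prop.~4.14]{Mac}. First, $\Lambda_R$ is a uniform (i.e.\ relatively dense) approximate lattice in $R$. Second, if a uniform approximate lattice $\Xi$ generates a Zariski-dense subgroup of a solvable $S$-adic group with nilpotent radical $N$, then $\Xi_N$ is a uniform approximate lattice in $N$.

The hull $R'$ of $\Lambda_R$ (see Lemma \ref{L:hull}) is normal in $G$ and co-compact in $R$, so it contains $U$. The maximal torus of its nilpotent radical is normal in $G$, hence central, hence trivial. So that nilpotent radical is $U$, and $\Lambda_U$ is an approximate lattice in $U$. By Proposition \ref{P:AL}, the images of $\Lambda$ in $G/U$ and $G/R$ are approximate lattices.

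\begin{proposition}\label{P:unip}
There are a unipotent $\Q$-group $\bU$, a decomposition $\bU_S=U_1\times U_2$ and a faithful epimorphism $\pi:\bU_S\to U$ with kernel $U_2$ such that, identifying $\bU(\Q)$ with its image:
\begin{enumerate}
\item $\cM(\bU,U_1)$ is Zariski-dense in $\bU$ and commensurable with $\Lambda_U$;
\item $\Delta$ normalises $\bU(\Q)$ and acts through a homomorphism $a:\Delta\to\Aut(\bU)(\Q)$ whose image stabilises $U_1$ and $U_2$;
\item $a(\Lambda)$ is relatively compact in $\Aut(U_2)\times\Aut(\bU)(\A^S)$;
\item $\bU(\Q)\subset\Delta$.
\end{enumerate}
\end{proposition}

This is essentially contained in \cite[Prop.~1.1, Prop.~4.12, Cor.~4.13]{Mac}.

\begin{proof}
Apply the theorem quoted in the introduction to $\Lambda_U$. The hull $\bU'$ of $\cM(\bU,U_1)$ is normal in $\bU$, and $U_1\subset\bU'_S$ by Lemma \ref{L:inclusion}. Replace $\bU$ by $\bU'$, and then divide by the largest normal $\Q$-subgroup killed by $\pi$. By Proposition \ref{P:AL}(3) the commensurability class of the model set does not change. This gives (1). Part (2) follows from Lemmas \ref{L:goursat} and \ref{L:inclusion}.

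By (1) there are $x_1,\dots,x_n\in\langle\Lambda\rangle\cap\bU(\Q)$ whose logarithms form a basis of the Lie algebra of $\bU$. The sets $\{\lambda x_j\lambda^{-1}:\lambda\in\Lambda\}$ are $\Lambda$-bounded, hence bounded modulo $U_1$. Taking logarithms and using $\Lambda=\Lambda^{-1}$, we get (3).

Let $x\in\bU(\Q)$. By (3), $\{\lambda^{-1}x\lambda x^{-1}:\lambda\in\Lambda\}$ is bounded modulo $U_1$, so it lies in $\Lambda_UF$ with $F$ finite. Thus $x\Lambda x^{-1}\subset\Lambda^3F$, and taking inverses gives $x\Lambda x^{-1}\prec\Lambda$. The same holds for $x^{-1}$, whence (4).
\end{proof}

\subsection{The semi-simple quotient}
Write the adjoint group of $G/R$ as $\bar G=\bar G_{nc}\times\bar G_c$, the product of its non-compact and of its compact simple factors. Let $g\mapsto\bar g$ be the map $G\to\bar G$. Theorem \ref{T:ss} applies to the image of $\Lambda$ in $\bar G_{nc}$. We fix the resulting blocks and the faithful epimorphism $\pi_{nc}:\bar\bL_S\to\bar L_1\simeq\bar G_{nc}$.

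The set $\cM(\bar\bL,\bar L_1)$ is Zariski-dense, since its hull is normal and it is infinite in each $\Q$-simple factor. By Lemma \ref{L:goursat}, conjugation by $\delta\in\Delta$ lifts to a $\Q$-automorphism of $\bar\bL$. This automorphism is inner on $\bar L_1$. Every Galois orbit of absolutely simple factors of $\bar\bL$ occurs in $\bar L_1$, so it is inner. We obtain a homomorphism $s:\Delta\to\bar\bL(\Q)$ such that $\pi_{nc}(s(\delta))$ is the image of $\delta$ in $\bar G_{nc}$, and $s(\Lambda)\sim\cM(\bar\bL,\bar L_1)$.

The next lemma adapts an argument of Venkataramana, see \cite{LZ}.

\begin{lemma}\label{L:big}
Let $\Delta_0$ be a normal subgroup of $\Delta$ with $\Lambda\prec\Delta_0$. For each $i$ there is a $J_i$-arithmetic subgroup $D_i\subset\bL_i(\Q)$ whose image lies in $s(\Delta_0)$. Here $J_i=I_i^+$ if the block is large, and $J_i=I_i^+\cup\{w\}$ for some isotropic finite place $w\notin I_i$ if it is small.
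\end{lemma}

\begin{proof}
Write $(K,\bH,I)$ for the block and $\cM$ for $\cM(\bL_i,L_{1,i})$. Let $D'\subset\bH(K)$ be the inverse image of $s(\Delta_0)$, so that $\cM\prec D'$. Let $\Omega$ be the closure of $D'$ in the restricted product of the groups $\bH(K_u)$, $u\notin I$. By strong approximation $\cM$ is dense in a neighbourhood of $e$ in this product, so $\Omega$ is open. As $D'$ is dense in $\Omega$, we have $\bH(K)\cap\Omega\subset\cM D'\prec D'$. So $D'$ has finite index in $\bH(K)\cap\Omega$. The group $\Omega$ contains the Archimedean factors, which are connected. Hence $D'$ contains an $I^+$-arithmetic group. This settles the large case.

Suppose that the block is small. The image of $D'$ in the rank one group $\bar L_{1,i}$ is Zariski-dense and is normalised by the image of $\Delta$. A Zariski-dense discrete subgroup has discrete normaliser, so $D'$ is not discrete by (i). Hence $\Omega$ is not compact. As $\Omega$ contains a maximal compact subgroup of almost every factor, its projection to some $\bH(K_w)$ is not compact. The place $w$ is finite and isotropic. Proper open subgroups of $\bH(K_w)$ are compact \cite{Pra}, so this projection is onto. Then $\Omega\cap\bH(K_w)$ is open and normal in $\bH(K_w)$, hence equal to it. So $D'$ contains an $(I^+\cup\{w\})$-arithmetic group.
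\end{proof}

\begin{lemma}\label{L:compact}
There is an epimorphism $\bar\pi:\bar\bL_S\to\bar G$ with first component $\pi_{nc}$ such that $\bar\delta=\bar\pi(s(\delta))$ for all $\delta\in\Delta$.
\end{lemma}

\begin{proof}
Let $c\in\bar G_c$ commensurate the image $\bar\Lambda$ of $\Lambda$. Its conjugates under $\bar\Lambda$ lie in a compact set and in finitely many translates of $\bar\Lambda$, so they are finite in number. Thus finitely many cosets of the centraliser of $c$ cover $\bar\Lambda$, and $c=e$ by Zariski-density.

It follows that the $\bar G_c$-component of $\bar\delta$ is a homomorphic function of $s(\delta)$. Apply Theorem \ref{T:super} to this homomorphism and to the groups $D_i$ given by Lemma \ref{L:big} for $\Delta_0=\Delta$. The resulting morphisms have commuting images, by Zariski-density of arithmetic subgroups. Together with $\pi_{nc}$ they define a regular homomorphism $\bL_S\to\bar G$ that sends $\cM(\bL,L_1)$ to a set commensurable with $\bar\Lambda$. It is an epimorphism since $\bar\Lambda$ is Zariski-dense, so it factors through $\bar\bL_S$. For $\delta\in\Delta$, the element $\bar\delta^{-1}\bar\pi(s(\delta))$ of $\bar G_c$ commensurates $\bar\Lambda$, hence is trivial.
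\end{proof}

\subsection{A rational Levi subgroup}
Put $\rho=(s,a)$ and let $\bA\subset\bar\bL\times\Aut(\bU)$ be the hull of $\rho(\Lambda)$. It is connected, it is normalised by $\rho(\Delta)$, and it contains $\Inn(\bU)$ by Proposition \ref{P:unip}(1). Put $\Delta_0=\rho^{-1}(\bA(\Q))$. Replacing $\Lambda$ by $\Lambda_{\Delta_0}$, we assume that $\Lambda\subset\Delta_0$.

Let $\psi:G\to\bar G\times\Aut(U)$ be the natural map. As $\rho(\Delta_0)$ is Zariski-dense in $\bA$, the group $\bA_S$ stabilises $U_1$ and $U_2$. For the same reason, $\bar\pi$ and restriction to $U_1\simeq U$ define an epimorphism $\pi_A$ from $\bA_S$ onto the algebraic image of $\psi$, with $\pi_A\circ\rho=\psi$ on $\Delta_0$. It is injective on $\bA(\Q)$, because $\pi_{nc}$ and $\pi$ are injective on rational points. It is also injective on
$$A_1:=\ker\big(\bA_S\to\bar\bL_S/\bar L_1\times\Aut(U_2)\big).$$
By Proposition \ref{P:unip}(3), $\rho(\Lambda)$ is bounded modulo $A_1$.

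\begin{lemma}\label{L:radical}
The unipotent radicals of $A_1$ and $\bA$ are $\Inn(U_1)$ and $\Inn(\bU)$.
\end{lemma}

\begin{proof}
The unipotent radical of $A_1$ contains $\Inn(U_1)$. It is normal in $\bA_S$, so $\pi_A$ maps it injectively into $\psi(U)=\pi_A(\Inn(U_1))$. This gives the first claim.

Let $\bA'=\bA/\Inn(\bU)$ and let $\mathbf N$ be its largest connected reductive normal subgroup, which is defined over $\Q$. By the first claim, the identity component of $A_1$ maps into $\mathbf N_S$. So the image of $\rho(\Lambda)$ in $(\bA'/\mathbf N)(\Q)$ is adelically bounded, hence finite. By Zariski-density $\bA'=\mathbf N$.
\end{proof}

Write $\bA=\Inn(\bU)\rtimes\bar\bM$ with $\bar\bM$ a reductive $\Q$-group. The map $\bar\bM\to\bar\bL$ is onto. Its kernel has solvable image under $\pi_A$, which is injective on rational points. So the identity component of the kernel is a torus $\bT$, and the kernel is central. Put $\bM=\bL\times\bT$.

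Choose a Levi subgroup $M$ of $G$ with the same algebraic image under $\psi$ as $\bar\bM_S$ under $\pi_A$. The group $F_0=M\cap\ker\psi$ is central in $G$, hence finite, and $\ker\psi=V\times F_0$ by \eqref{E:levi}. Let $\iota:\bM\to\bar\bM$ be the natural isogeny, precomposed with the $n$-th power map of $\bT$, where $n\geq1$ kills the algebraic group $F_0$. Since $\bL$ is simply connected, $\pi_A\circ\iota$ lifts through $\psi_{|M}$ to an epimorphism $\bM_S\to M$. Letting $\bM$ act on $\bU$ through $\iota$, we have extended $\pi$ to an epimorphism
$$\pi:(\bU\rtimes\bM)_S\to G.$$
It has finite kernel on $\bM(\Q)$.

Consider the abstract group $P=V\rtimes\bM(\Q)$, its projection $\pr$ to $\bM(\Q)$, and the homomorphism $j:P\to G$, $j(v,m)=v\pi(m)$. The kernel of $j$ is finite. Put $\Lambda_P=j^{-1}(\Lambda^2)$ and $\Delta_P=j^{-1}(\Delta)$.

\begin{proposition}\label{P:levi}
There is a split subtorus $T_1\subset\bT_S$ such that, with $M_1=L_1\times T_1$:
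\begin{enumerate}
\item $\Lambda\prec j(\Lambda_P)X$ for some $X\subset\bU(\Q)$ bounded modulo $U_1$;
\item $\pr(\Lambda_P)\sim\cM(\bM,M_1)$, and this set is Zariski-dense in $\bM$;
\item $M_1$ acts trivially on $U_2$, and $\pi:M_1\to M$ has finite kernel and co-compact image;
\item $\bT$ has no non-trivial $\Q$-character;
\item $\pr(\Delta_P)$ contains a group $D=D_0\times\prod_iD_i$, where the $D_i$ are $J_i$-arithmetic as in Lemma \ref{L:big} and $\cM(\bT,T_1)\prec D_0\subset\bT(\Z_S)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{E:levi} and Lemma \ref{L:radical}, $A_1=\Inn(U_1)\rtimes\bar M_1$ with $\bar M_1=A_1\cap\bar\bM_S$. For $\lambda\in\Lambda$ write $\rho(\lambda)=m_\lambda\Inn(x_\lambda)$ with $m_\lambda\in\bar\bM(\Q)$ and $x_\lambda\in\bU(\Q)$. The $m_\lambda$ are bounded modulo $\bar M_1$ and the $\Inn(x_\lambda)$ are bounded modulo $\Inn(U_1)$. The rational points of the centre of $\bU$ are co-compact in its adelic points. So we can choose the $x_\lambda$ in a set $X$ bounded modulo $U_1$.

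The set $Y=\{\lambda x_\lambda^{-1}\}$ is $\Lambda$-bounded. Its image $\rho(Y)=\{m_\lambda\}$ lies in finitely many cosets of $\bar\bM(\Z_S)$, hence of $\iota(\bM(\Q))$. If $\delta\in\Delta_0$ and $m\in\bM(\Q)$, then
\begin{equation}\label{E:lift}
\rho(\delta)=\iota(m)\iff\psi(\delta)=\psi(\pi(m))\iff\delta\in F_0V\pi(m).
\end{equation}
So $Y\prec j(P)$, and $Y\prec j(\Lambda_P)$ by Lemma \ref{L:basic}. As $\Lambda\subset YX$, we get (1).

By \eqref{E:lift}, $\pr(\Lambda_P)$ is bounded modulo $\iota^{-1}(\bar M_1)$. The identity component of this normal subgroup is $L'\times T'$, where $L'$ is a product of simple factors of $L_1$ and $T'$ is a subtorus of $\bT_S$. Let $T_1$ be the maximal split subtorus of $T'$. Then $\pr(\Lambda_P)$ is bounded modulo $L'\times T_1$, so $\pr(\Lambda_P)\prec\cM(\bM,M_1)$. Since $\pi_{nc}$ is injective on $\bar L_1$ and $\pi_A$ is injective on $A_1$, the map $\pi$ has finite kernel on $M_1$. Hence $\pi(\cM(\bM,M_1))$ is locally finite. By (1), $\pi(\pr(\Lambda_P))$ is commensurable with the image of $\Lambda$ in $M\simeq G/U$, which is an approximate lattice. Proposition \ref{P:AL}(3) now gives the commensurability in (2). Zariski-density follows from (1) and the definition of $\bA$.

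The set $\cM(\bL_i,L_{1,i})$ is unbounded in each simple factor of $L_{1,i}$. Indeed, it is an approximate lattice of that factor if $|I_i|=1$, and it is dense in it by strong approximation otherwise. So (2) forces $L'=L_1$. Thus $\iota(M_1)\subset A_1$, and $M_1$ acts trivially on $U_2$.

The image of $\Lambda_R$ in $M$ is relatively dense in the centre of $M$. It is covered by finitely many translates of $\pi(\cM(\bL,L_1)\times\cM(\bT,T_1))$. Being central, it is covered by finitely many translates of $\pi(\cM(\bT,T_1))$. So $\pi(T_1)$ is co-compact in the centre of $M$, which completes (3). As $\pi$ is proper on $T_1$, we also get $T_1\subset\cM(\bT,T_1)C_0$ with $C_0$ compact.

Let $\chi$ be a $\Q$-character of $\bT$. The homomorphism $\prod_{v\in S}|\chi|_v$ is trivial on $\bT(\Z_S)$, so it is bounded, hence trivial, on $T_1$. Since $T_1$ is a product over the places, each $|\chi|_v$ is trivial on $T_1$. So $\chi(\cM(\bT,T_1))$ is bounded in the ideles, hence finite. By (2) $\chi$ is trivial. This is (4).

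Take the $D_i$ from Lemma \ref{L:big} applied to $\Delta_0$, and let $d,d'\in D_i$. As $\bU(\Q)\subset\Delta_0$, their images in $\bar\bL(\Q)$ are $s(\delta),s(\delta')$ for some $\delta,\delta'\in\rho^{-1}(\bar\bM(\Q))$. The kernel of $\bar\bM\to\bar\bL$ is central, so $\rho([\delta,\delta'])=\iota([d,d'])$. By \eqref{E:lift} and $F_0\subset\Delta$, we have $[d,d']\in\pr(\Delta_P)$. Replace $D_i$ by its commutator subgroup, which has finite index, and put $D_0=\pr(\Delta_P)\cap\bT(\Z_S)$. Then (5) follows from (2).
\end{proof}

\section{The centre of the unipotent radical}\label{S:centre}

It remains to understand $\Lambda_P$. We call a subset of $\Delta_P$ $\Lambda$-bounded if its image under $j$ is. The group $D$ is finitely generated, and it is Zariski-dense in $\bM$ because $\cM(\bM,M_1)\prec D$.

\subsection{Choice of the Levi subgroup}
Let $\bV$ be the centre of $\bU$ and $V_1=\bV_S\cap U_1$. Then $V\cap\bU(\Q)=\bV(\Q)$ and $\Lambda_V\sim\cM(\bV,V_1)$. View $V$ as a $\Q$-vector space. It is a quotient of $\bigoplus_{v\in S}\bV(\Q)\otimes\Q_v$, so it is a direct sum of irreducible algebraic $\Q$-representations of $\bM$. The invariant vectors form the subspace $Z$ of elements of $V$ that are central in $G$. Put $E=\bV(\Q)+Z$, a subgroup of $\Delta$.

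\begin{lemma}\label{L:conj}
After conjugating $\pi_{|\bM_S}$ by an element of $V$, we have $E\rtimes D\subset\Delta_P$ and $\Lambda_P\prec E\rtimes D$.
\end{lemma}

\begin{proof}
The module $V/E$ has no non-zero invariant vector. If $v\in\Delta\cap V$, the commutators $mv-v$ for $m\in\pr(\Lambda_P)$ form a $\Lambda$-bounded subset of $V$, which is finite modulo $\bV(\Q)$. By Zariski-density the class of $v$ in $V/E$ is invariant. So $\Delta\cap V=E$, and the part of $\Delta_P/E$ above $D$ is the graph of a cocycle $D\to V/E$.

This cocycle takes values in a finite sum of non-trivial irreducible representations $E_0$. Each has $H^1(D,E_0)=0$. Indeed, if $D_0$ acts non-trivially, some central $t\in D_0$ has $t-1$ invertible on $E_0$. Otherwise some $D_i$ has no non-zero fixed vector, and inflation--restriction embeds $H^1(D,E_0)$ in $H^1(D_i,E_0)=0$. So the cocycle is a coboundary, and a conjugation by an element of $V$ makes it zero. The part of $\Delta_P$ above $D$ is then $E\rtimes D$. We conclude since $\pr(\Lambda_P)\prec D$.
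\end{proof}

This conjugation does not affect Proposition \ref{P:levi}. Every subspace $E'$ with $\bV(\Q)\subset E'\subset E$ is the direct sum of $\bV(\Q)$ and a trivial module. Call $E'$ \emph{admissible} if $\Lambda_P\prec E'\rtimes D$. In that case
$$\Lambda':=\Lambda_P^2\cap(E'\rtimes D)\sim\Lambda_P,$$
and every subset of $D$ bounded modulo $M_1$ has a $\Lambda$-bounded lift to $E'\rtimes D$.

\subsection{The finite places}
To treat all factors of $\bM$ together, we allow the index $i=0$, with $\bL_0=\bT$ and $L_{1,0}=T_1$.

\begin{lemma}\label{L:present}
For each $i$ there is an approximate subgroup $\Xi_i\subset D_i$ commensurable with $\cM(\bL_i,L_{1,i})$ with the following properties. The group $\Gamma_i=\langle\Xi_i\rangle$ is finitely generated, has bounded image in $\bL_i(\A_f)/(L_{1,i})_f$, and is presented on the generating set $\Xi_i$ by relations of length $3$. For $i\neq0$ it is $I_i^+$-arithmetic.
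\end{lemma}

\begin{proof}
Let $\Gamma_i$ be the inverse image in $D_i$ of a compact open subgroup of $\bL_i(\A_f)/(L_{1,i})_f$. It is $I_i^+$-arithmetic if $i\neq0$ and lies in $\bT(\Z_S)$ if $i=0$, so it is finitely generated. Let $\mathcal X$ be the quotient of the Lie group $\bL_i(\R)/(L_{1,i})_\infty$ by a maximal compact subgroup. If $i\neq0$, the orbits of $\Gamma_i$ in this symmetric space are dense by strong approximation. If $i=0$, then $\mathcal X$ is a vector space, and we replace it by the span of the image of $\Gamma_i$.

In both cases $\mathcal X$ is simply connected and $\Gamma_i\mathcal O=\mathcal X$ for a large open ball $\mathcal O$. Put $\Xi_i=\{\gamma\in\Gamma_i:\gamma\mathcal O\cap\mathcal O\neq\emptyset\}$. It is commensurable with $\cM(\bL_i,L_{1,i})$, and Macbeath's theorem \cite[I.8.10]{BrH} gives the presentation.
\end{proof}

\begin{lemma}\label{L:finite}
Let $E'$ be admissible. For each $i$ there is a map $q_i:\Gamma_i\to E'$ such that:
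\begin{enumerate}
\item $\{(q_i(\gamma),\gamma):\gamma\in\Xi_i^n\}$ is $\Lambda$-bounded for every $n$;
\item $q_i(\Gamma_i)$ lies in a finite dimensional space $E''$ with $\bV(\Q)\subset E''\subset E'$, and has bounded image in $(E''\otimes\A_f)/(V_1)_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift each element of $\Xi_i$ to $E'\rtimes D$, in such a way that the lifts form a $\Lambda$-bounded set $\hat\Xi_i$. Lift each element of word length $n\geq2$ to a product of $n$ elements of $\hat\Xi_i$. This defines $q_i$ and gives (1).

The values of the relators on $\hat\Xi_i$ form a $\Lambda$-bounded set $Y\subset E'$, so $Y\prec\cM(\bV,V_1)$. By Lemma \ref{L:present}, the kernel of $\langle\hat\Xi_i\rangle\to\Gamma_i$ is generated by $\Gamma_iY$. Thus $\langle\hat\Xi_i\rangle$ is generated by $\Gamma_iY$ and finitely many elements $(v_k,\gamma_k)$. The span $E''$ of $\bV(\Q)$, $Y$ and the $v_k$ is finite dimensional.

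By Proposition \ref{P:levi}(3) and Lemma \ref{L:present}, $\Gamma_i$ acts on $(E''\otimes\A_f)/(V_1)_f$ through a compact group. So $\Gamma_i(Y\cup\{v_k\}_k)$ has bounded image there. Every bounded subset of this totally disconnected abelian group generates a bounded subgroup. Hence the additive group generated by $\Gamma_i(Y\cup\{v_k\}_k)$ has bounded image. It contains $q_i(\Gamma_i)$.
\end{proof}

Since $\pr(\Lambda')\prec\prod_i\Xi_i$, there are a finite set $F\subset D$ and a $\Lambda$-bounded set $Y'\subset E'$ such that
\begin{equation}\label{E:product}
\Lambda'\subset F\Big(\prod_i\hat\Xi_i\Big)Y'.
\end{equation}
Taking $E'=E$, we see that some finite dimensional subspace is admissible. From now on $E'$ is an admissible subspace of minimal dimension, and $\Lambda'$, $q_i$, $\hat\Xi_i$ refer to it.

\subsection{The real place}
Write $E'=\bV(\Q)\oplus\bY(\Q)$, where $\bY$ is a vector $\Q$-group with $\bY(\Q)\subset Z$. Define
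$$\tilde\bG=(\bU\times\bY)\rtimes\bM,\qquad N=U_1\rtimes M_1 .$$
By Proposition \ref{P:levi}(3), $N$ is normal in $\tilde\bG_S$. The inclusion $\bY(\Q)\subset Z$ extends linearly at each place. So $\pi$ extends to an epimorphism $\tilde\bG_S\to G$, which agrees with $j$ on $E'\rtimes\bM(\Q)\subset\tilde\bG(\Q)$.

\begin{proposition}\label{P:shear}
There is a shear $\theta$ of $\tilde\bG_S$ such that $\Lambda'$ is bounded modulo $\theta(N)$. If $\bT$ or $Z$ is trivial, then $\theta=\id$.
\end{proposition}

\begin{proof}
Let $B=(E'\otimes\R)/(V_1)_\infty$. The group $(M_1)_\infty$ acts trivially on $B$, so each $\Xi_i$ acts by uniformly bounded operators. The $\Lambda$-bounded subsets of $E'$ are bounded in $B$. By Lemma \ref{L:finite}(1), each $q_i$ is therefore a quasi-cocycle of $\Xi_i$ with values in $B$.

\emph{Large blocks.} The set $\Xi_i$ is an approximate lattice in $L_{1,i}$. By strong approximation, $\Gamma_i$ is dense in each rank one factor of $L_{1,i}$. So $q_i(\Xi_i)$ is bounded in $B$ by Theorem \ref{T:vanish}.

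\emph{Small blocks.} Here $\Xi_i=\Gamma_i$. Each $d\in D_i$ lies in $\Delta_P$ by Lemma \ref{L:conj}, so $d\hat\Xi_id^{-1}=\{(dq_i(\gamma),d\gamma d^{-1}):\gamma\in\Gamma_i\}$ is $\Lambda$-bounded. Comparing with $\hat\Xi_i$, we find that $q_i(d\gamma d^{-1})-dq_i(\gamma)$ is bounded in $B$ on $\Gamma_i\cap d^{-1}\Gamma_id$. So $q_i(\Xi_i)$ is bounded in $B$ by Proposition \ref{P:rankone}.

\emph{The torus.} Write $E'=(E'\cap Z)\oplus E_*$, where $E_*$ is the sum of the non-trivial irreducible submodules. For $d\in D$, the commutators of $d$ with the elements of $\hat\Xi_0$ form the set $(d-1)q_0(\Xi_0)$, which is thus $\Lambda$-bounded. As $E'$ is a semi-simple $D$-module, the projection onto $E_*$ is a rational linear combination of operators $d-1$. So the $E_*$-component of $q_0(\Xi_0)$ is bounded in $B$.

Let $B_Z$ be the image of $(E'\cap Z)\otimes\R$ in $B$. Projecting along $E_*$ gives a homomorphism
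$$E'\rtimes\Gamma_0\to B_Z\times(\Gamma_0\otimes\R).$$
The image of $\Lambda'^2\cap(E'\rtimes\Gamma_0)$ is an approximate subgroup of a Euclidean space. By Schreiber's theorem \cite[Prop.~2]{Sch}, it is at finite Hausdorff distance from a vector subspace. Its points above a bounded subset of $\Gamma_0\otimes\R$ come from finitely many elements of $\Gamma_0$, so they form a bounded set. The subspace therefore meets $B_Z$ trivially, and lies in the graph of a linear map. Hence there is a linear map $\varphi:\Gamma_0\otimes\R\to(E'\cap Z)\otimes\R$ such that $q_0-\varphi$ is bounded in $B$ on $\Xi_0$.

The functions $\log|\chi|_v$, for $\chi$ in a basis of the $\Q_v$-characters of $\bT$ and $v\in S$, define a proper homomorphism $\bT_S\to\R^r$. As $\Gamma_0$ is discrete in $\bT_S$, it induces an injection $\Gamma_0\otimes\R\to\R^r$. Extend $\varphi$ linearly to $\R^r$ and compose with $\tilde\bG_S\to\bT_S\to\R^r$. Then $\theta(g)=\varphi(g)g$ is a shear, and it is trivial if $\bT$ or $Z$ is.

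We have now bounded $\theta^{-1}(\hat\Xi_i)$ modulo $N$ at the real place, for every $i$. Lemma \ref{L:finite}(2) bounds it at the finite places. So each $\hat\Xi_i$ is bounded modulo $\theta(N)$. The same holds for $Y'$, since $V_1\subset\theta(N)$. We conclude by \eqref{E:product}.
\end{proof}

\section{Proofs of the main theorems}\label{S:proofs}

\subsection{Groups without central torus}

\begin{proof}[Proof of Theorem \ref{T:main}]
Proposition \ref{P:scheme} gives (iii)$\Rightarrow$(ii). Epimorphisms are open, so (ii)$\Rightarrow$(i).

Assume (i), keep the notation of \S\ref{S:centre}, and put $\tilde\cM=\cM(\tilde\bG,\theta(N))$. By Propositions \ref{P:levi}(1) and \ref{P:shear}, $\Lambda\prec\pi(\tilde\cM)$. The group $\tilde\bG$ has no non-trivial $\Q$-character by Proposition \ref{P:levi}(4). The group $N$ is generated by unipotent subgroups and the split torus $T_1$. The map $\pi$ sends $U_1=\theta(U_1)$ isomorphically onto $U$, and $\theta$ is trivial modulo the unipotent radical. So by Proposition \ref{P:levi}(3), $\pi_{|\theta(N)}$ has finite kernel and closed co-compact image $U\pi(M_1)$.

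The hull of $\tilde\cM$ contains $\bU$ by Proposition \ref{P:unip}(1) and maps onto $\bM$ by Proposition \ref{P:levi}(2). It therefore equals $(\bU\times\bY')\rtimes\bM$ for a subgroup $\bY'\subset\bY$. As $\Lambda'\prec\tilde\cM$, the space $\bV(\Q)\oplus\bY'(\Q)$ is admissible. By minimality $\bY'=\bY$, that is, $\tilde\cM$ is Zariski-dense.

The map $\pi$ has finite kernel on $\tilde\bG(\Q)$. So the largest normal $\Q$-subgroup killed by $\pi$ is finite. Let $\bG$ be the quotient by it. A power of every character of $\tilde\bG$ descends to $\bG$, so $\theta$ descends to a shear. Let $G_1$ be the image under this shear of the algebraic image of $N$. It contains the image of $\theta(N)$ with finite index. Thus $(\bG,\pi,G_1)$ is an arithmetic datum and $\Lambda\prec\pi(\cM(\bG,G_1))$. By Proposition \ref{P:AL}(3) the two sets are commensurable. This proves (iii).

If the radical of $G$ is unipotent, then $\pi$ kills $\bT$, so $\bT$ is trivial. If the centre of $G$ is finite, then $Z$ is trivial. In both cases $\theta=\id$.

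Finally, let $(\bG',\pi',G_1')$ be another datum for $\Lambda$. Lemma \ref{L:goursat} gives a unique $\Q$-isomorphism $\beta:\bG\to\bG'$ with $\pi'\circ\beta=\pi$, and $\beta(\cM(\bG,G_1))\sim\cM(\bG',G_1')$. By Lemma \ref{L:inclusion}, applied twice, $\beta(G_1)=G_1'$. The claim on automorphisms is the case of the data $(\bG,\alpha\circ\pi,G_1)$ and $(\bG,\pi,G_1)$.
\end{proof}

Corollary \ref{C:class} follows from Theorem \ref{T:main} and Proposition \ref{P:scheme}.

\subsection{Arbitrary groups}

\begin{proof}[Proof of Theorem \ref{T:general}]
As before, (ii)$\Rightarrow$(i). Assume (i). The inverse image $\Lambda_1$ of $\Lambda^2$ in $G'\times C$ is an approximate lattice whose image in $G$ is commensurable with $\Lambda$. It is commensurated by $\Delta':=G'\cap\Comm_G(\Lambda)$, and $\Delta'C$ has finite index in $\Comm_G(\Lambda)$.

Let $\ell:C\to\R^r$ be a proper continuous homomorphism with co-compact image. As an abstract group, $C$ embeds in a power of $\mathbb C^*$, and $\mathbb C^*\simeq\R/\Z$. Fix an injective abstract homomorphism $\eta:C\to(\R/\Z)^k$ and put
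$$B=\{(\ell(c),x)\in\R^r\times\R^k: c\in C,\ x+\Z^k=\eta(c)\},\qquad\epsilon(\ell(c),x)=c.$$
Then $\epsilon$ is a well-defined surjective homomorphism with kernel $\Z^k$. Let $\Lambda^\sharp\subset G'\times B$ be the inverse image of $\Lambda_1$ under $\id\times\epsilon$, and let $n=r+k$.

The set $\Lambda^\sharp$ is an approximate subgroup. Its projection to $G'\times\R^r$ is the approximate lattice $(\id\times\ell)(\Lambda_1)$. Its square meets $\R^k$ in finitely many cosets of $\Z^k$, because $\Lambda_1^2\cap\ker\ell$ is finite. By Proposition \ref{P:AL}(2), $\Lambda^\sharp$ is an approximate lattice in $G'\times\R^n$. Its hull maps onto $G'$, so it is normal and the quotient is a real vector group. The image of $\Lambda^\sharp$ there is finite, and is an approximate lattice by Proposition \ref{P:AL}(1). So this quotient is trivial and $\Lambda^\sharp$ is Zariski-dense. Now $G'\times\R^n$ has no non-trivial central torus, and $\Delta'$ commensurates $\Lambda^\sharp$. By Theorem \ref{T:main}, $\Lambda^\sharp$ is arithmetic. This proves (iii$'$).

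Assume (iii$'$). The commensurator of $\Lambda^\sharp$ has the form $\Delta''\times\R^n$, where the closure of $\Delta''$ has finite index in $G'$. The group $\Delta''$ commensurates $\Lambda^\sharp$ inside $G'\times B$. Hence $\Delta''C$ commensurates $\Lambda$, which gives (ii).

An approximate lattice is commensurable with a model set if and only if it is laminar \cite[Prop.~A.6]{Mac}, and homomorphic images of laminar approximate subgroups are laminar \cite[Lem.~3.3]{MacClosed}. So the last assertion follows from (iii$'$) and Proposition \ref{P:scheme}.
\end{proof}

\appendix
\section{Approximate subgroups}

The facts below are standard, see \cite{MacClosed, Mac, Hru}.

\subsection{Commensurability}

\begin{lemma}\label{L:basic}
Let $\Lambda$ be an approximate subgroup of a group $G$.
\begin{enumerate}
\item If $X\prec Y_1$ and $X\prec Y_2$, then $X\prec Y_1^{-1}Y_1\cap Y_2^{-1}Y_2$. In particular, for a subgroup $H$, the set $\Lambda_H$ is an approximate subgroup, and $X\prec\Lambda$ and $X\prec H$ together imply $X\prec\Lambda_H$.
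\item The subsets $X\subset\Comm_G(\Lambda)$ with $X\prec\Lambda$ are stable under products and inverses.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), cover $X$ by finitely many sets $f_1Y_1\cap f_2Y_2$ and pick a point in each non-empty one. For (2), note that $\Lambda f=f(f^{-1}\Lambda f)\prec\Lambda$ for $f\in\Comm_G(\Lambda)$.
\end{proof}

\begin{lemma}\label{L:hull}
Let $\Lambda$ be an approximate subgroup of an $S$-adic linear group $G$, or of the rational points of a $\Q$-group. There is a smallest algebraic subgroup $H$ with $\Lambda\prec H$, called the \emph{hull} of $\Lambda$. It is connected and normalised by the commensurator of $\Lambda$. If $\Lambda$ is an approximate lattice in $G$, then $\Lambda_H\sim\Lambda$ is a Zariski-dense approximate lattice in $H$.
\end{lemma}

\begin{proof}
The algebraic subgroups $H$ with $\Lambda\prec H$ are stable under finite intersections, passage to the identity component, and conjugation by the commensurator. The descending chain condition gives the first claims. If $\Lambda$ is an approximate lattice, then $\Lambda_H\mathcal F=G$ for a Borel set $\mathcal F$ of finite measure. For every $g\in G$ we have $\Lambda_H(\mathcal Fg^{-1}\cap H)=H$. By Fubini's theorem along a Borel section of $H\backslash G$, some $\mathcal Fg^{-1}\cap H$ has finite measure in $H$.
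\end{proof}

\subsection{Approximate lattices}

\begin{proposition}[{\cite[Prop.~4.1, Prop.~4.2]{Mac}, \cite[Lem.~A.4]{Hru}}]\label{P:AL}
Let $\Lambda$ be an approximate subgroup of a second countable locally compact group $G$, let $N$ be a closed normal subgroup, and let $p:G\to G/N$ be the projection.
\begin{enumerate}
\item Suppose that $\Lambda$ is an approximate lattice. Then $\Lambda_N$ is an approximate lattice in $N$ if and only if $p(\Lambda)$ is locally finite, and in that case $p(\Lambda)$ is an approximate lattice.
\item If $\Lambda_N$ and $p(\Lambda)$ are approximate lattices in $N$ and $G/N$, then $\Lambda$ is one in $G$.
\item If $\Lambda$ is an approximate lattice and $\Lambda\prec\Xi$ for a locally finite approximate subgroup $\Xi$, then $\Lambda\sim\Xi$.
\end{enumerate}
\end{proposition}

Part (3) is usually stated for nested approximate lattices. The form above follows by considering $\Lambda^2\cap\Xi^2\subset\Xi^2$.

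\end{document}
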